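\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\down}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\up}[1]{\left\lceil #1\right\rceil}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\KKK}{{\mathcal K}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{\sim_{\mathbb Q}}
\newcommand{\HH}{\mathbf{H}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
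\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\title{Ascending chain conditions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the global ACC for log canonical threefolds in characteristic
$p>5$. In every dimension and every characteristic $p>0$, we deduce both
the global ACC and the ACC for log canonical thresholds from resolution
of singularities and the Minimal Model Program.
\end{abstract}
\maketitle

\section{Introduction}
Fix a prime $p$. Unless another ground field is named, varieties are
defined over an algebraically closed field $k$ of characteristic $p$. For
an lc pair $(X,\Delta)$ and an effective $\RR$-Cartier divisor $D\ne0$,
the \textit{log canonical threshold} $c(X,\Delta,D)$ is the largest $c$
for which $(X,\Delta+cD)$ is lc. We write $\Delta\in I$ if the non-zero
coefficients of $\Delta$ belong to $I$. Given $I\subset[0,1]$ and
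$J\subset\RR_{>0}$, put
\[
\mathcal{T}_n(I,J):=\{c(X,\Delta,D)\mid \dim X\le n,\ \Delta\in I,\
D\in J\}.
\]
This set has a global companion. Consider lc pairs $(X,\Delta)$ with
$\dim X\le n$ and $\Delta\in I$, together with projective surjective
morphisms $X\to S$ such that $K_X+\Delta\equiv0$ over $S$ (the base may
be a point). Let $\mathcal{G}_n(I)$ be the set of coefficients of those
components of such $\Delta$ which dominate $S$.

\begin{conjecture}[Shokurov; see \cite{Sh}, \cite{HMX2}]
\label{conj}
Let $I$ and $J$ satisfy the descending chain condition (DCC). Then
$\mathcal{T}_n(I,J)$ satisfies the ascending chain condition (ACC), and
$\mathcal{G}_n(I)$ is finite.
\end{conjecture}

The second assertion is called the \textit{global ACC}. The following
cases have been established:
\begin{enumerate}
\item
both assertions in characteristic zero, by Hacon, McKernan and Xu
\cite{HMX2};
\item
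both assertions for surfaces \cite{Sh}, \cite{A0}, \cite{A};
\item
the first assertion for threefolds in characteristic $p>5$, by Birkar
\cite{Bi}.
\end{enumerate}
The last result rests on the global ACC for surfaces. As far as we know,
the global ACC in characteristic $p$ was open in every dimension
$n\ge3$. Recent work on fourfolds accordingly uses the ACC for thresholds
at points of codimension three \cite{Wa}. We settle the three-dimensional
case.

\begin{theorem}
\label{three}
If $p>5$ and $I$ satisfies the DCC, then $\mathcal{G}_3(I)$ is finite.
\end{theorem}

Nothing in the argument is special to threefolds. Denote by $\HH_n$ the
hypothesis that log resolutions exist and the log MMP works in dimension
at most $n$; the precise statement is \ref{hyp}. It does not include
abundance or any vanishing theorem. Since $\HH_3$ is known for $p>5$,
Theorem \ref{three} is a particular case of our main theorem.

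\begin{theorem}
\label{main}
Assume $\HH_n$, and let $I$ and $J$ satisfy the DCC. Then
\begin{enumerate}
\item
$\mathcal{G}_n(I)$ is finite;
\item
$\mathcal{T}_n(I,J)$ satisfies the ACC;
\item
the ACC also holds for those $c=c(X,\Delta,D)\in\mathcal{T}_{n+1}(I,J)$
for which $(X,\Delta+cD)$ has a $\QQ$-factorial dlt modification.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) For $n\ge4$ the hypothesis $\HH_n$ is open (see \cite{HW} for partial
results), so in these dimensions Theorem \ref{main} is conditional.

(ii) The proof in \cite{HMX2} uses Nadel vanishing, invariance of log
plurigenera, and the fact that a subvariety through a very general point
of a variety of general type is of general type. All three fail in
characteristic $p$. We replace lc centers with the fibers of a rational
fibration, as in \cite{EKL} and \cite{HK}, using the trace of Frobenius
instead of differentiation. We then apply Schwede's $F$-adjunction
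\cite{Sc} to the generic fiber, regarded as a variety over the field of
\emph{$p$-th powers} of functions on the base. Over this field every
exceptional divisor enters the different with coefficient at least $1$.
\end{remark}

The next example shows that the global problem in dimension $n$ is a part
of the local one in dimension $n+1$.

\begin{example}
Let $(V,bD)$ be a projective klt pair such that $D\neq0$ is an effective
$\QQ$-Cartier Weil divisor, $b\in\QQ_{>0}$ and $K_V+bD\qq0$. Suppose that
a multiple of $D$ is very ample, and let $X\supset D_X$ be the normal
affine cone over $V$ and the cone over $D$. The blow-up of the vertex
shows that $c(X,0,D_X)=b$.
\end{example}

\section{Preliminary results}
Our terminology is that of \cite{Ko2}, except that $a(E,X,\Delta)$
denotes the \emph{log} discrepancy. A dlt pair is by definition an lc
pair having a log resolution on which all exceptional divisors have
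positive log discrepancy. The letter $q$ always stands for a power of
$p$.

\subsection{The hypothesis $\HH_n$}
\label{hyp}
It consists of the following statements in dimension at most $n$.
\begin{enumerate}
\item
A projective variety over a field $\kappa$ with
$[\kappa:\kappa^p]<\infty$, together with a proper closed subset, has a
projective log resolution.
\item
Let $(X,\Delta)$ be a projective $\QQ$-factorial dlt pair over an
algebraically closed field. Then the cone theorem holds, and each
negative extremal ray contains a curve $C$ with
$(K_X+\Delta)\cdot C\ge-2n$. For any morphism $X\to S$ to a projective
variety, some $(K_X+\Delta)$-MMP over $S$ ends with a minimal model or a
Mori fiber space.
\end{enumerate}
For $n=3$ the first statement is proved in \cite{CP}. The second is
proved for $n=3$ and $p>5$ in \cite{HX}, \cite{Bi}, \cite{BW},
\cite{HNT}. Running the MMP on a log resolution of a compactification, we
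see that under $\HH_n$ every lc pair of dimension at most $n$ has a
$\QQ$-factorial dlt modification.

\subsection{Generic points}
Fix an algebraically closed field $\Omega$ of uncountable transcendence
degree over $k$. A point $x\in X(\Omega)$ is \emph{generic} if it lies
over the generic point of $X$. Any two generic points are conjugate under
$\operatorname{Aut}(\Omega/k)$. For an ample $\QQ$-divisor $H$ on a
projective variety $X$, let
\[
\varepsilon(H):=\inf_{x\in C\subset X_\Omega}\frac{H\cdot C}{\mult_xC}
\]
be its Seshadri constant at a generic point $x$. Then
$H^{\dim V}\cdot V\ge\varepsilon(H)^{\dim V}$ for every subvariety
$V\ni x$.

\subsection{Frobenius}
\label{frob}
Let $X$ be a normal variety over a field $\kappa$ with
$[\kappa:\kappa^p]<\infty$. For a Weil divisor $L$, the trace of
Frobenius is a $q^{-1}$-linear map
$\Tr\colon\OOO_X(K_X+qL)\to\OOO_X(K_X+L)$. If $\kappa$ is algebraically
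closed, then in coordinates at a smooth point it sends
$z^{q\beta}(z_1\cdots z_n)^{q-1}dz$ to $z^\beta dz$ and kills the other
monomials.

For a Cartier divisor $L$, the $q^{-1}$-linear maps
$\varphi\colon\OOO_X(-L)\to\OOO_X$ correspond to the sections $u$ of
$(1-q)K_X+L$. Let $\pp$ be the maximal ideal at a regular point of the
scheme $X$. By Fedder's lemma, $\varphi$ preserves $\pp$ and is non-zero
on the residue field if and only if
\begin{equation}
\label{socle}
u\notin\pp^{[q]}\quad\text{and}\quad u\pp\subset\pp^{[q]}.
\end{equation}
See \cite{Sc} for these facts.

\subsection{Inseparable base change}
\label{tower}
Let $k_0\subset\Omega$ be finitely generated over $k$. Let $F_0$ be a
normal projective variety over $k_0$ such that $k_0$ is algebraically
closed in its function field $\KKK_0$. For $j\ge0$ put
$k_j:=k_0^{1/p^j}$ and $\KKK_j:=\KKK_0k_j$, and let $F_j$ be the
normalization of $F_0$ in $\KKK_j$. Taking $p^j$-th powers shows that
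$k_j$ is algebraically closed in $\KKK_j$. Let $e\ge0$ be the least
integer for which $\KKK_e/k_e$ is separable. For $j\gg0$ the variety
$\bar F:=F_j\times_{k_j}\Omega$ is normal and independent of $j$.

\begin{proposition}[\cite{Ta}, \cite{PW}, \cite{JW}]
\label{base}
The pull-back of $K_{F_j}$ to $F_{j+1}$ is linearly equivalent to
$K_{F_{j+1}}+(p-1)C_j$, where $C_j$ is an effective Weil divisor. If
$j<e$, then $C_j$ moves in a pencil.
\end{proposition}
\begin{proof}
The variety $F_j$ is the quotient of $F_{j+1}$ by the sheaf $\FFF$ of
derivations which kill $\KKK_j$. By the canonical bundle formula for such
quotients, the equivalence holds with $\OOO(C_j)=\det\FFF^\vee$.
Evaluation on a $p$-basis of $k_{j+1}$ embeds $\FFF$ into $\OOO^r$, where
$r=\operatorname{tr.deg}_kk_0$. The Pl\"ucker coordinates are sections of
$\det\FFF^\vee$, not all zero.

If $j<e$, then $\operatorname{rk}\FFF<r$ by MacLane's criterion. Suppose
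that the Pl\"ucker coordinates are proportional over $k_{j+1}$. Then
$\FFF$ is generically spanned by derivations which preserve $k_{j+1}$.
These form a proper restricted Lie subalgebra of
$\operatorname{Der}(k_{j+1}/k_j)$. By Jacobson's correspondence they kill
an element of $k_{j+1}\setminus k_j$. This element lies in $\KKK_j$,
which is impossible.
\end{proof}

\begin{proposition}[Miyaoka--Mori; {\cite[II.5.8]{Ko1}}]
\label{MM}
Let $V$ be a normal projective $d$-fold over $\Omega$, and let $H$ be an
ample $\QQ$-divisor with $K_V\cdot H^{d-1}<0$. Then every smooth point of
$V$ lies on a curve $C$ with
\[
H\cdot C\le\frac{2d\,H^d}{-K_V\cdot H^{d-1}}.
\]
\end{proposition}

\section{Lemmas}

\subsection{Notation}
\label{setup}
In \ref{trace}--\ref{degree}, $X$ is a normal projective $n$-fold over
$k$, $H$ is an ample $\QQ$-Cartier Weil divisor with
$\varepsilon(H)\ge1$, and $B$ is an effective $\QQ$-divisor such that
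\[
K_X+B\qq\delta H,\qquad 0<\delta\le1.
\]
Put $L:=(2n+4)H$. Divisors and sections are taken on $X_\Omega$ unless
another field is indicated. For a generic point $x$ and an integer $t>0$
put
\[
\Bs_t(x):=\bigcap\bigl\{\Supp D\mid 0\le D\qq H,\ \mult_xD\ge t\bigr\},
\]
where an empty intersection is $X_\Omega$. These closed sets increase
with $t$.

The first lemma is the argument of Musta\c{t}\u{a} and Schwede \cite{MS}.

\begin{lemma}
\label{trace}
Let $y_1\ne y_2$ be generic points. For each $q$, let $s_q$ be a section
of a Cartier divisor $l_qH$ with $0\le l_q\le q+O(1)$. Let $q\gg0$, and
let $v_i$ be a germ at $y_i$ of a section of $K_X+qL-l_qH$. Then there is
a global section $v$ such that
\[
\Tr(s_qv)\equiv\Tr(s_qv_i)\mod \mm_{y_i}^2,\qquad i=1,2.
\]
\end{lemma}
\begin{proof}
Blow up the two points, with exceptional divisors $E_1$, $E_2$. Since
$\varepsilon(H)\ge1$, the divisor $(2n+3)H-(n+1)(E_1+E_2)$ is ample. By
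Fujita's vanishing theorem, for $q\gg0$ the sections of $K_X+qL-l_qH$
separate jets of order $(n+1)q$ at both points simultaneously. It remains
to note that $\mm^{(n+1)q}\subset(\mm^2)^{[q]}$.
\end{proof}

\begin{corollary}
\label{mult}
\textup{(i)} The linear system $|K_X+L|$ defines a birational map.

\textup{(ii)} Let $x$ and $y\in\Bs_t(x)$ be generic points. Put
$\gamma(t):=(2n+5)t+n$. Then every effective $D\qq H$ satisfies
\[
\mult_xD<\gamma(t)\,(\mult_yD+1).
\]
\end{corollary}
\begin{proof}
Taking $s_q=1$, we see that $|K_X+L|$ separates generic points and
tangent vectors at them. This proves (i).

For (ii) put $\beta:=1/(\mult_yD+1)$. For a sufficiently divisible $N$,
let $s$ be a section of $N\beta H$ with divisor $N\beta D$, and put
$s_q:=s^{\up{q/N}}$. For $q\gg0$ we have $\mult_ys_q<q$, so
$s_q\notin\mm_y^{[q]}$. By Lemma \ref{trace} there is $v$ such that
$\Tr(s_qv)$ does not vanish at $y$. By \ref{frob} its multiplicity at $x$
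is at least $\beta\mult_xD-n$. Add $B$ to its divisor and divide by
$2n+4+\delta$. We obtain an effective divisor $\qq H$ which misses $y$.
Since $y\in\Bs_t(x)$, this gives $\beta\mult_xD-n<(2n+5)t$.
\end{proof}

\subsection{}
\label{weight}
Let $\kappa\supset k$ be a field, and let $W\subset X_\kappa$ be an
integral closed subscheme of codimension $r$ which dominates $X$. Its
generic point is a regular point of $X_\kappa$; denote the maximal ideal
there by $\pp$. We say that $W$ \emph{has weight $\sigma$} if, for some
Cartier multiple $bH$, there is a linear subsystem of $|bH|$ whose base
locus has $W$ as an irreducible component and whose members have
multiplicity at least $b\sigma$ along $W$. By convention $X_\kappa$ has
every weight.

The following construction of an $F$-pure center is close to the one in
\cite{CTX}.

\begin{lemma}
\label{center}
If $W$ has weight $\sigma$, then for each $q$ there is a section $u_q$ of
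a Cartier divisor $l_qH$ which satisfies \eqref{socle}, with
$l_q\le rq/\sigma+O(1)$.
\end{lemma}
\begin{proof}
If $r=0$, take $u_q=1$. Otherwise let $\mathfrak a$ be the base ideal of
the linear system at the generic point of $W$. Then
$\pp^N\subset\mathfrak a$ for some $N$. Let $\nu$ be maximal with
$\mathfrak a^\nu\not\subset\pp^{[q]}$. Then $\nu b\sigma\le r(q-1)$. Some
product $u$ of $\nu$ sections of the system is not in $\pp^{[q]}$, while
$u\pp^N\subset\pp^{[q]}$. Choose, independently of $q$, sections of a
multiple of $H$ which generate $\pp$. Multiplying $u$ by fewer than $N$
of them, we achieve \eqref{socle}.
\end{proof}

\begin{lemma}[cf. \cite{Sc}]
\label{adj}
Let $\kappa$ be finitely generated over $k$, let $W\subset X_\kappa$ have
weight $\sigma$, and let $F$ be the normalization of $W$. For every
rational $\eta>\delta+r/\sigma$ there is a $\QQ$-divisor $\Gamma\ge0$
with $K_F+\Gamma\qq\eta H|_F$ such that
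\begin{enumerate}
\item
$\Gamma\ge B|_F$ over the smooth locus of $X$;
\item
$\mult_G\Gamma\ge1$ for every prime divisor $G\subset F$ lying over the
non-normal locus of $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $N$ such that $NB$ is integral and $N(K_X+B)\sim N\delta H$ is
Cartier. Write $q-1=jN-j'$ with $0\le j'<N$. Then
$(1-q)K_X+jN\delta H\sim jNB+j'K_X$. Adding a fixed multiple of $H$, we
get on $X$ a non-zero section $\psi$ of $(1-q)K_X+l'_qH$ with divisor
$\ge(q-1)B$, where $l'_qH$ is Cartier and $l'_q=\delta q+O(1)$. It does
not vanish on $W$, because $W$ dominates $X$.

Take $u_q$ from Lemma \ref{center} and put $l:=l_q+l'_q$. By \ref{frob},
the section $\psi u_q$ induces a non-zero $q^{-1}$-linear map
$\varphi\colon\OOO_W(-lH)\to\OOO_W$. Locally, let $\mathfrak c$ be the
conductor, and take $c\in\mathfrak c$ and $g\in\OOO_F$. The equality
$g\varphi(c)=\varphi(g^qc)$ shows that
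$\varphi(\mathfrak c)\subset\mathfrak c$. The equality
$c\varphi(g)=\varphi(c^qg)$ then shows that
$\varphi(g)\mathfrak c\subset\mathfrak c$, so $\varphi(g)\in\OOO_F$. Thus
$\varphi$ extends to $F$, where it defines an effective divisor
$\Gamma_q\sim(1-q)K_F+lH$.

Over the smooth locus of $X$, the same argument applies to the local map
defined by $u_q$ alone. Hence $\Gamma_q\ge\operatorname{div}(\psi)|_F$
there. Next, let $\mathfrak c$ have order $a\ge1$ along $G$. The
inclusion $\varphi(\mathfrak c)\subset\mathfrak c$ means that
$\down{(\mult_G\Gamma_q+a)/q}\ge a$, so $\mult_G\Gamma_q\ge q-1$.

For $q\gg0$ we have $l/(q-1)<\eta$. We obtain $\Gamma$ from
$\Gamma_q/(q-1)$ by adding an effective divisor
$\qq(\eta-l/(q-1))H$.
\end{proof}

\begin{lemma}
\label{degree}
Let $x$ be a generic point, and let $W\subset\Bs_t(x)$ be a
$d$-dimensional subvariety through $x$ which has weight $n$. Then
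$H^d\cdot W\le\bigl((4n+12)\gamma(t)\bigr)^n$.
\end{lemma}
\begin{proof}
Put $r:=n-d$. Choose the sections $u_q$ of Lemma \ref{center}, and
sections $z_1,\dots,z_r$ of a multiple of $H$ which generate $\pp$. Take
$y\in W$ generic over a countably generated field of definition of these
data. Then $y$ is a generic point of $X$, the $z_j$ extend to coordinates
$z_1,\dots,z_n$ at $y$, and
\[
u_q\equiv(\text{unit})\cdot(z_1\cdots z_r)^{q-1}
\mod (z_1^q,\dots,z_r^q).
\]
Fix $j\le r$. For every $v$ the section $\Tr(u_qz_jv)$ vanishes on $W$.
For the germ $v=z_j^{q-1}(z_{r+1}\cdots z_n)^{q-1}/(\text{unit})$ it is
congruent to $z_j$ modulo $\mm_y^2$. By Lemma \ref{trace} there are
sections $f_1,\dots,f_r$ of $K_X+L$ which vanish on $W$ and generate
$\pp$. There is also a section $f_0$ which does not vanish on $W$.

For large and divisible $b$, lift a basis of $H^0(W,bH)$ to $X_\Omega$
and multiply the lifts by all monomials of degree $b$ in
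$f_0,\dots,f_r$. The products are linearly independent modulo
$\pp^{b+1}$, and their number is
\[
(H^d\cdot W)\,\frac{b^n}{d!\,r!}+O(b^{n-1}).
\]
If the asserted inequality fails, then some non-trivial linear
combination $s$ of them has $\mult_xs\ge(4n+12)\gamma(t)b$. The divisor
\[
D:=\frac{\operatorname{div}(s)/b+B}{2n+5+\delta}\qq H
\]
has multiplicity at least $2\gamma(t)$ at $x$ and at most $1$ along $W$.
This contradicts Corollary \ref{mult}(ii).
\end{proof}

Regularity over an imperfect field is not a geometric property. We
therefore use an ultraproduct to resolve a bounded family.

\begin{lemma}
\label{bounded}
Assume $\HH_n$. Let $\kappa_i$, $i\ge1$, be fields with
$[\kappa_i:\kappa_i^p]\le p^n$. Let $V_i\subset\PP^{n+1}_{\kappa_i}$ be
integral of dimension $d\le n$, and let $D_i\subset V_i$ be reduced
subschemes of pure codimension one. Suppose that the degrees of $V_i$ and
$D_i$ are bounded. Then, for infinitely many $i$, there are
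\begin{enumerate}
\item
a resolution $T_i\to V_i$ and an snc divisor
$\Sigma_i=\sum_{j=1}^s\Sigma_{ij}$ with prime components $\Sigma_{ij}$,
such that $T_i\setminus\Sigma_i$ maps isomorphically onto an open subset
of $V_i\setminus D_i$;
\item
an ample divisor $A_i$ on $T_i$ such that $cA_i\pm K_{T_i}$ and
$cA_i\pm\Sigma_{ij}$ are ample and $|cM_i-A_i|\neq\varnothing$, where
$M_i$ is the pull-back of a hyperplane.
\end{enumerate}
Here $s$, $c$ and all intersection numbers of $A_i$, $K_{T_i}$,
$\Sigma_{ij}$ over $\kappa_i$ are independent of $i$.
\end{lemma}
\begin{proof}
We may assume that a fixed affine chart meets every $V_i$ and that the
coordinates $x_1,\dots,x_d$ are algebraically independent on $V_i$. Let
$\mathfrak q_i$ be the ideal of $V_i$ in this chart. Projecting, we find
a non-zero polynomial $h_i(x_1,\dots,x_d)$ of bounded degree which
vanishes on the affine part of $D_i$. Likewise, any $d+1$ coordinates
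satisfy on $V_i$ a relation of bounded degree.

Let $\kappa$ be the ultraproduct of the $\kappa_i$ for a non-principal
ultrafilter. The sequences $g_i\in\mathfrak q_i$ of bounded degree form a
prime ideal $\mathfrak q\subset\kappa[x]$ of dimension $d$. For ideals
with generators of bounded degree, primality and dimension are
first-order conditions on the coefficients \cite{DS}. Hence, for almost
all $i$, generators of $\mathfrak q$ give a prime ideal of dimension $d$
contained in $\mathfrak q_i$. This ideal is $\mathfrak q_i$.

Since $[\kappa:\kappa^p]\le p^n$, the projective variety $V$ defined by
$\mathfrak q$ has a log resolution $(T,\Sigma)$. We choose it so that
$T\setminus\Sigma$ is an open subset of the affine part of $V$ on which
$(h_i)$ does not vanish. Choose $A$ and $c$ as in (2). These data spread
out to flat families over a finitely generated subring $R\subset\kappa$,
with Gorenstein fibers for $T$. The inclusion $R\subset\kappa$ comes from
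homomorphisms $R\to\kappa_i$, defined for almost all $i$. After
localizing $R$, the pull-backs to $\kappa_i$ have the required open
immersions, ampleness properties, sections and intersection numbers.

By \cite{DS} again, $T_i$ and the $\Sigma_{ij}$ are integral. Finally,
the regularity of $T$ and of the strata of $\Sigma$ is expressed by
Zariski's Jacobian criterion, which involves the derivations dual to a
$p$-basis of $\kappa$. The $p$-basis and the derivations can be taken to
be ultraproducts of those of the $\kappa_i$. The criterion then consists
of finitely many polynomial identities, and these hold for almost all
$i$.
\end{proof}

\section{Proof of the main theorem}
We first reduce Theorem \ref{main} to the following statement about Mori
fiber spaces. The reduction goes along the usual lines; compare \cite{Sh}
and \cite{HMX2}.

\begin{proposition}
\label{gap}
Assume $\HH_n$, and let $I$ satisfy the DCC. There is $\lambda_0>0$ with
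the following property. Let $\pi\colon X\to S$ be a contraction of normal
projective varieties such that $X$ is $\QQ$-factorial,
$\dim S<\dim X\le n$, $\rho(X/S)=1$ and $-K_X$ is $\pi$-ample. Let
$\Delta\in I$ be such that $(X,\Delta)$ is lc over the generic point of
$S$ and
\[
K_X+\Delta\equiv-\lambda K_X\quad\text{over $S$},\qquad\lambda>0.
\]
Then $\lambda\ge\lambda_0$.
\end{proposition}

Below, the members of a sequence are brought over one field $k$ by base
change. The index $i$ is often omitted.

\subsection{From global to local}
\label{local}
We show that assertion (1) of Theorem \ref{main} implies (3). Suppose
that the thresholds $c_i=c(X_i,\Delta_i,D_i)>0$ strictly increase. Let
$f\colon(Y,\Delta_Y)\to(X,\Delta+cD)$ be a $\QQ$-factorial dlt
modification. Write $f^*D=D_Y+E'$, where $D_Y$ is the proper transform.

Since $c$ is the threshold, a component of $\down{\Delta_Y}$ lies in
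$\Supp f^*D$. If it is not exceptional, then $a+cb=1$ with
$a\in I\cup\{0\}$ and $b\in J$. By the DCC this happens for finitely many
$i$ only. So we may assume that $E'\ne0$.

For some component $E$ of $E'$, the intersection $E\cap D_Y$ dominates
$f(E)$. Indeed, otherwise $E'$ would be $f$-nef over a generic point of
$f(E')$, contrary to the negativity lemma. By adjunction, the
normalization of $E$ carries an lc pair which is numerically trivial over
$f(E)$. Its coefficients have the form
\[
\frac{m-1+a+c_ib}{m},
\]
where $m$ is a positive integer, and $a$ and $b$ are finite sums of
elements of $I\cup\{1\}$ and $J$, respectively \cite[Chs.~3, 4]{Ko2}.
Moreover, $b>0$ for some component which dominates $f(E)$.

The numbers of this form in $[0,1]$ satisfy the DCC. By (1) we may assume
that the coefficient of that component is independent of $i$. Either it
equals $1$, or $m$ is bounded. In both cases $a+c_ib$ is constant along a
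subsequence. Since we may take $a$ and $b>0$ non-decreasing, this is a
contradiction.

\subsection{From local to global}
By \ref{local} and induction on $n$, it remains to prove (1) assuming
(2). Suppose that $K_{X_i}+\Delta_i\equiv0$ over $S_i$, and that
$\Delta_i$ has a horizontal component $D_i$ whose coefficient $b_i$
strictly increases with $i$.

Compactify $X\to S$ and take a log resolution $Y$. Let $\Delta_Y$ be the
horizontal part of the sum of the proper transform of $\Delta$ and the
reduced exceptional divisor. On the generic fiber we have
$K_Y+\Delta_Y\equiv N$, where $N\ge0$ is exceptional over $X$. Hence
$(Y,\Delta_Y)$ has a minimal model $(X',\Delta')$ over $S$.

On a common model of the generic fibers write $N\equiv P+N'$, where $P$
is the pull-back of $K_{X'}+\Delta'$ and $N'\ge0$. Intersecting with a
power of an ample divisor from $X$, we see that the nef divisor $P$ is
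numerically trivial and that $N'$ is exceptional over $X$. In particular,
$D$ is not contracted on $X'$; denote its image by $D'$.

The $(K_{X'}+\Delta'-bD')$-MMP over $S$ ends with a Mori fiber space
$X''\to S''$. Over the generic point of $S$ it is crepant for
$K_{X'}+\Delta'$. Thus $(X'',\Delta'')$ is lc over the generic point of
$S''$, the divisor $K_{X''}+\Delta''$ is numerically trivial over $S''$,
and $D''$ and $-K_{X''}$ are ample over $S''$.

Over the generic point of $S''$, the threshold of $D''$ with respect to
$\Delta''-b_iD''$ is at least $b_i$. By (2) it exceeds $b_i$ for
$i\gg0$. So we can raise $b_i$ to some $b_i'\in(b_i,b_{i+1})$, as close
to $b_i$ as we like, and keep the pair lc there. The set $I\cup\{b_i'\}$
satisfies the DCC. We obtain pairs as in Proposition \ref{gap} with
$\lambda_i\to0$, a contradiction.

\subsection{Main assumption}
It remains to prove Proposition \ref{gap}. Suppose that there is a
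sequence of pairs as in its statement with $\lambda_i\to0$. We may assume
that $\dim X_i=n$. We pass to subsequences freely, and ``bounded'' means
bounded independently of $i$.

Choose a very ample divisor $A_S$ on $S$ such that
$H_0:=-K_X+\pi^*A_S$ is ample, and a rational number
$\lambda'\in(\lambda,2\lambda)$. Take $j\ge i$ so large that, for
$H_1:=H_0+j\pi^*A_S$, the divisor $\lambda'H_1-(K_X+\Delta)$ is ample.
Then $K_X+B\qq\lambda'H_1$ for some $\QQ$-divisor $B\ge\Delta$.

Apply Propositions \ref{base} and \ref{MM} to the generic fiber of $\pi$,
polarized by $-K_X$. They give $\varepsilon(H_1)\le2n$. Put
$m:=\up{1/\varepsilon(H_1)}$, $H:=mH_1$ and $\delta:=\lambda'/m$. We are
now in the situation of \ref{setup}, with
\[
1\le\varepsilon(H)<2n+1,\qquad \delta_i\to0.
\]
Let $x$ be a generic point. For $t\ge2n+1$ the set $\Bs_t(x)$ contains a
curve through $x$. For $t\le i$ it lies in the fiber of $\pi$, as one
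sees by pulling back members of $|A_S|$ through $\pi(x)$.

\subsection{The fibration}
For every fixed $t$ we may assume that $\dim_x\Bs_t(x)$ is independent of
$i\gg0$. This number is non-decreasing in $t$. Let $d\ge1$ be its
maximum, attained at $t_0$. Then there are integers $t_i\to\infty$ with
\[
\dim_x\Bs_{t_0}(x)=\dim_x\Bs_{t_i}(x)=d.
\]
Let $W\ni x$ be a $d$-dimensional component of $\Bs_{t_0}(x)$. It is also
a component of $\Bs_{t_i}(x)$. By Corollary \ref{mult}(ii), every divisor
in the definition of $\Bs_{t_i}(x)$ has multiplicity at least
\[
\sigma=\sigma_i:=t_i/\gamma(t_0)-1
\]
along $W$. Thus $W$ has weight $\sigma_i\to\infty$. By Lemma
\ref{degree}, $H^d\cdot W\le v$ for a constant $v$.

Take $y\in W$ generic over the algebraic closure of $k(x)$. Then $y$ is a
generic point of $X$. Since $\sigma\ge t_0$, we have
$\Bs_{t_0}(y)\subset\Bs_{t_i}(x)$. Near $y$ the larger set coincides with
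$W$, while the smaller one has dimension $d$. Hence $W$ is the only
component of $\Bs_{t_0}(y)$ through $y$. It follows that $W$ is invariant
under $\operatorname{Aut}(\Omega/k(y))$, so its field of definition $k_W$
lies in the perfect closure of $k(y)$.

Identify $k(y)$ with $\KKK_0:=k(X)$, and let $k_0\subset\KKK_0$ consist
of the elements algebraic over $k_W$. Then $k_0$ is algebraically closed
in $\KKK_0$, and $W$ is the closure of $y$ over the algebraic closure of
$k_0$. In other words, $W$ is the reduced geometric generic fiber of a
rational fibration $X\dashrightarrow Z$, where $Z$ is a normal projective
model of $k_0$. Since $\pi(W)$ is a point, $k(S)\subset k_0$.

For $j\ge-1$ put $k_j:=k_0^{1/p^j}$, and let $W_j\subset X_{k_j}$ be the
reduced closure of $y$ over $k_j$. For $j\ge0$ the normalizations $F_j$
of the $W_j$ form a tower as in \ref{tower}, and $\bar F$ is the
normalization of $W$. Put $F:=F_0$. Note that $F$ is also the
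normalization of $W_{-1}$.

\begin{lemma}
\label{insep}
The number $e$ of \ref{tower} is bounded. So is the self-intersection
$(H|_F)^d$ over $k_0$. The subscheme $W_{-1}$ has weight tending to
infinity.
\end{lemma}
\begin{proof}
The scheme $W_e$ is geometrically integral and becomes $W$ over $\Omega$.
Therefore the space of sections of $bH$ vanishing to a given order along
$W_e$ commutes with this base change. Thus $W_e$ has weight $\sigma$.

For $0\le a\le e+1$, raising to the power $p^a$ is a local homomorphism
from the local ring of $X_{k_e}$ at $W_e$ to that of $X_{k_{e-a}}$ at
$W_{e-a}$. It takes sections of $bH$ to sections of $p^abH$. Hence
\begin{equation}
\label{wt}
\text{$W_{e-a}$ has weight $\sigma/p^a$.}
\end{equation}

For a divisor on some $F_j$, let $\deg$ denote the $H$-degree of its
pull-back to $\bar F$. Since $\varepsilon(H)\ge1$, Proposition \ref{MM}
gives $\deg K_{\bar F}\ge-2nv$. For the same reason $\deg C_j\ge1$ when
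$j<e$, because some member of the pencil passes through $y$. So for
$a\le e$, Proposition \ref{base}, Lemma \ref{adj} and \eqref{wt} yield
\[
-2nv+a(p-1)\le\deg K_{F_{e-a}}\le(\delta+np^a/\sigma)\,v.
\]
For a fixed $a>(2n+1)v$ and $i\gg0$ this is impossible. Hence $e$ is
bounded. The other two assertions follow from
$(H|_F)^d\le[k_e:k_0]\,v\le p^{ne}v$ and from \eqref{wt} with $a=e+1$.
\end{proof}

\subsection{Adjunction to the fiber}
By Corollary \ref{mult}(i), a subsystem of $|K_X+L|$ defines a map
$X\dashrightarrow\PP^{n+1}$ which is birational onto its image. Take a
log resolution $Y$ of $(X,\Delta)$ on which both this map and the map to
$Z$ are morphisms. Let $M$ be the pull-back of a hyperplane. Then
\begin{equation}
\label{M}
(2n+5)H-M\quad\text{is $\QQ$-linearly equivalent to an effective
divisor.}
\end{equation}
Let $\Theta$ be the sum of the proper transform of $\Delta$ and the
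reduced exceptional divisor. Let $F'$ be the generic fiber of $Y\to Z$.
It maps birationally onto $F$; denote by $\Theta_F$ the image of
$\Theta|_{F'}$.

Over the generic point of $S$ the pair $(X,\Delta)$ is lc and
$K_X+\Delta$ is ample. Since $k(S)\subset k_0$, the divisor
$K_{F'}+\Theta|_{F'}$ is big.

\begin{lemma}
\label{small}
There are rational numbers $\eta=\eta_i\to0$ and divisors
$\Gamma\ge\Theta_F$ such that $K_F+\Gamma\qq\eta H|_F$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{adj} to $W_{-1}\subset X_{k_0^p}$. By Lemma \ref{insep}
we can take $\eta_i\to0$. Let $G$ be a prime divisor on $F$, regarded as
a divisor over $X$. If $G$ is not exceptional over $X$, then the required
inequality along $G$ follows from \ref{adj}(1).

Suppose that the center $V$ of $G$ on $X$ has dimension at most $n-2$.
The residue field of $W_{-1}$ at the image of $G$ is $k(V)\,k_0^p$. If
$W_{-1}$ were normal at that point, we would have
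\[
k(G)=k(V)\,k_0^p\subset k(V)\,k(G)^p.
\]
Then $\Omega^1_{k(G)/k(V)}=0$, so $k(G)$ would be algebraic over $k(V)$.
But $k(G)$ has transcendence degree $n-1$ over $k$. Hence $W_{-1}$ is not
normal there, and $\mult_G\Gamma\ge1$ by \ref{adj}(2).
\end{proof}

\subsection{A bounded model}
From now on intersection numbers are taken over $k_0$. Let
$V\subset\PP^{n+1}_{k_0}$ be the image of $F'$. Its degree $M^d$ is
bounded, by \eqref{M} and Lemma \ref{insep}. Let $\Theta_V$ be the image
of $\Theta|_{F'}$ on the normalization $V^\nu$. We claim that $\Theta_V$
has bounded degree.

Take a minimal model of $(Y,\Theta)$ over the image of $Y$ in
$Z\times\PP^{n+1}$, and let $(F'',\Theta'')$ be its generic fiber over
$Z$. By the cone theorem, $K_{F''}+\Theta''+2nM$ is nef. Put
$Q:=K_{F''}+\Theta''+(2n+1)M$. Then
\[
(K_{V^\nu}+\Theta_V)\cdot M^{d-1}\le Q\cdot M^{d-1}\le Q^d
=\operatorname{vol}\bigl(K_{F'}+\Theta|_{F'}+(2n+1)M\bigr).
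\]
Pushing sections forward to $F$, we see from Lemma \ref{small} and
\eqref{M} that this volume is bounded. On the other hand, $M$ is an ample
Cartier divisor on $V^\nu$. So $K_{V^\nu}\cdot M^{d-1}\ge-2nM^d$, by
Propositions \ref{base} and \ref{MM}. This proves the claim.

The non-zero coefficients of $\Theta_V$ are bounded away from zero, so
its support has bounded degree too. Apply Lemma \ref{bounded} to $V$ and
the image of $\Supp\Theta_V$. We get $(T,\Sigma=\sum\Sigma_j)$ and $A$.
Every prime divisor on $T$ outside $\Sigma$ is a divisor on $F'$ outside
$\Supp\Theta$. In particular, it is not contracted on $F$. The divisors
$H$, $M$ and $A$ are nef, so \eqref{M} and \ref{bounded}(2) show that
$H\cdot A^{d-1}$, computed on a common model, is bounded.

\subsection{The limit boundary}
Passing to a limit of boundaries on a bounded model is an idea from
\cite{A} and \cite{HMX1}. Here the limit turns out to be numerically
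trivial, so no invariance of plurigenera is needed.

Let $(F^\sharp,\Theta^\sharp)$ be the generic fiber of a minimal model of
$(Y,\Theta)$ over $Z$. The divisor $P:=K_{F^\sharp}+\Theta^\sharp$ is nef
and big, and $\Theta^\sharp\in I\cup\{1\}$. Take a normal model $U$ which
dominates $F'$, $F^\sharp$ and $T$, and write the pull-back of $P$ as
$K_U+\Phi_U$. The coefficients of $\Phi_U$ are at most $1$. Along the
divisors of $F'$ they are at most those of $\Theta$. Hence the image of
$\Phi_U$ on $T$ has the form $\Phi_i-N$, where
\[
\Phi_i=\sum_j\phi_{ij}\Sigma_j,\qquad\phi_{ij}\le1,
\]
and $N\ge0$ has no component in $\Sigma$. The divisor $R_i:=K_T+\Phi_i$
is the sum of the image of $P$ and $N$, so it is pseudo-effective.

Let $\Xi$ be the pull-back of $K_F+\Gamma$ to $U$ minus $K_U+\Phi_U$. Its
image on $F$ is effective by Lemma \ref{small}, and $-\Xi$ is nef over
$F$. By the negativity lemma $\Xi\ge0$. The image of $\Xi$ on $T$ is at
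least $N$. Therefore
\[
0\le R_i\cdot A^{d-1}\le(P+\Xi)\cdot A^{d-1}=\eta_i\,H\cdot A^{d-1}
\longrightarrow0.
\]
In particular, the $\phi_{ij}$ are bounded from below, and we may assume
that $\phi_{ij}\to\phi_j$. Put $\Phi:=\sum\phi_j\Sigma_j$ on each
$T=T_i$.

If $d\ge2$, then $R_i\cdot(cA\pm K_T)\cdot A^{d-2}\ge0$ and
$R_i\cdot(cA\pm\Sigma_j)\cdot A^{d-2}\ge0$. Hence
$R_i^2\cdot A^{d-2}\to0$ as well. The intersection numbers of $A$, $K_T$
and the $\Sigma_j$ do not depend on $i$. So for every $i$ we have
\[
(K_T+\Phi)\cdot A^{d-1}=0,\qquad(K_T+\Phi)^2\cdot A^{d-2}=0,
\]
where the second equality is omitted if $d=1$. By the Hodge index
theorem,
\begin{equation}
\label{trivial}
K_T+\Phi\equiv0.
\end{equation}

\subsection{Conclusion}
Let $G$ be any prime divisor on $F^\sharp$, and let
$\theta\in I\cup\{0,1\}$ be its coefficient in $\Theta^\sharp$. Since $P$
is nef, the negativity lemma gives
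\[
1-\theta\ge a(G,T,\Phi_i-N)\ge a(G,T,\Phi_i)
=w_0+\sum_jw_j(1-\phi_{ij}).
\]
Here $w_0:=a(G,T,\Sigma)$ and $w_j:=\mult_G\Sigma_j$ are non-negative
integers. There are numbers $\epsilon_i\to0$, $0<\epsilon_i\le1$, such
that $1-\phi_j\le(1+\epsilon_i)(1-\phi_{ij})$ for all $j$; when
$\phi_j=1$ this holds because $\phi_{ij}\le1$. Thus
\[
a(G,T,\Phi)=w_0+\sum_jw_j(1-\phi_j)\le1-\theta+\epsilon_i.
\]
The left hand side is at most $2$, so it belongs to a finite set
independent of $i$ and $G$. By the DCC, for $i\gg0$ there is no element
of $I\cup\{0,1\}$ in any of the intervals $(1-a,\,1-a+\epsilon_i]$ with
$a$ in this finite set. Hence, for $i\gg0$,
\[
\theta\le1-a(G,T,\Phi)\qquad\text{for all $G$.}
\]

Write the pull-back of $K_T+\Phi$ to $U$ as $K_U+\Psi$. We have shown
that the image of $\Psi$ on $F^\sharp$ is at least $\Theta^\sharp$. By
\eqref{trivial},
\[
0<P^d=(K_{F^\sharp}+\Theta^\sharp)\cdot P^{d-1}
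\le(K_U+\Psi)\cdot P^{d-1}=0.
\]
This contradiction proves Proposition \ref{gap}, and with it Theorems
\ref{main} and \ref{three}.\qed

\medskip
The role of the field $k_0^p$ is already visible on a surface.

\begin{example}
Let $X=\PP(1,1,l)$ with coordinates $x_0,x_1,x_2$ and $l\gg0$. The
fibration is given by $z=x_1/x_0$. Here $F=\PP^1_{k(z)}$, and the vertex
gives one exceptional point $G\in F$.

Over $k(z)$ we have $W_0=\{x_1=zx_0\}$, and the pull-back of $K_X+W_0$ to
$F$ is $K_F+(1-1/l)G$. Over $k(z^p)$ we have
$W_{-1}=\{x_1^p=z^px_0^p\}$. This curve is not normal at the vertex, and
the pull-back of $K_X+W_{-1}$ is $K_F+\bigl(1+(p-2)/l\bigr)G$. Thus the
coefficient of $G$ reaches $1$, while the degree grows only by
$(p-1)/l$.
\end{example}

\subsection*{Concluding remarks}
(i) The passage to $k_0^p$ divides the weight by $p$. For this reason our
proof gives no uniformity in $p$.

(ii) For fourfolds in characteristic $p>5$, the only missing ingredient
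in the ACC for log canonical thresholds is now the existence of
$\QQ$-factorial dlt modifications.

\end{document}
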